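# Recombining the roots: Bivariate factoring over finite fields in softly linear time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a Las Vegas algorithm that factors a polynomial $f\in\mathbb F_q[x,y]$ of total degree $d$ in expected $d^2(\log dq)^{O(1)}$ bit operations. It works for every input and in every characteristic. Since $f$ has about $d^2/2$ coefficients, the exponent of $d$ is optimal. The best previous worst-case bound that we know of is $\tilde O(d^3)$, due to Lecerf.

Like Dutta, Saxena and Sinhababu, we split the polynomial into power series roots after a random substitution, and linearize by the logarithmic derivative. We show that three random traces determine which roots belong to the same factor. We also show that a random substitution, together with a random modulus of degree about $d^{1/5}$, leaves only $\tilde O(d^{4/5})$ unknowns. In characteristic zero the method reduces bivariate to univariate factoring in $O(d^\omega)$ operations, where $\omega$ is a matrix multiplication exponent.

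## 1 Introduction

Two bivariate polynomials of total degree $d$ can be multiplied or divided in $\tilde O(d^2)$ operations. With randomness, the same holds for their gcd. No such bound has been available for factoring.

The usual approach factors $f$ modulo an irreducible polynomial $m(x)$, lifts these *local factors* to a power of $m$, and groups them into true factors. Lifting takes softly linear time. The bottleneck is the grouping step, called *recombination*. We study two questions.

**(1)** Can bivariate polynomials over a finite field be factored in softly linear time, in the worst case?

**(2)** Can recombination be done for the price of the lifting and one linear system in the local factors?

We answer both affirmatively.

### 1.1 Previously known results

Factoring by lifting and recombination goes back to Zassenhaus [Zas69]. Polynomial time was reached in the 1980s [Kal85, Len85]. Recombination was later made into a linear problem using traces and logarithmic derivatives [SSH92, vH02, BHKS09]. In characteristic zero or large, precision $O(d)$ suffices for it [BLSSW04, Lec06].

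Lecerf [Lec10] treated all characteristics. Apart from univariate factoring, his algorithms take $\tilde O(d^{\omega+1})$ operations deterministically and $\tilde O(d^3)$ with randomness. Randomized recombinations aiming at cost $d^\omega$ were proposed in [BLSSW04, Lec06]. To our knowledge, their analysis was withdrawn in [Lec07] and replaced by a cubic bound. Later refinements such as [Wei17] gain on special inputs.

Softly linear bounds were known in two neighbouring settings. Gao and Lauder [GL02] obtained almost linear time *on average* over inputs. Lecerf [Lec07] obtained a softly optimal randomized reduction in *three or more* variables, in characteristic zero or large. There the input already has size $\Omega(d^3)$, which hides the cost of the bivariate step.

Dutta, Saxena and Sinhababu [DSS17] study the circuit size of factors, and do not consider the cost of dense factoring.

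### 1.2 Our results

**Field.** We write $K$ for a perfect field, $\overline K$ for its algebraic closure, and $p$ for its characteristic. Finite fields are given explicitly.

**Cost.** Over a finite field we count bit operations, and $\tilde O$ hides powers of the logarithms of the degree and the field size. In characteristic zero we count field operations. We fix $2<\omega\le2.4$ such that $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations [CW90].

**Regular polynomials.** A polynomial is *regular* of degree $n$ if it is monic in $y$, and its degree in $y$ and its total degree both equal $n$. Separability always refers to the last variable.

**Theorem 1.** *There is a Las Vegas algorithm that, given a nonzero $f\in\mathbb F_q[x,y]$ of total degree $d$, outputs its irreducible factors and their multiplicities in expected $d^2(\log dq)^{O(1)}$ bit operations.*

No hypothesis on $f$ or $q$ is needed. We do not optimize the exponent of $\log q$. The first ingredient answers question (2).

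**Theorem 2.** *Let $N\ge2$ and let $K$ be finite with $|K|\ge12N$. Let $F\in K[x,y]$ be regular of degree $n\le N$, and let $m\in K[x]$ be monic irreducible of degree $k\le N$. Suppose that $F\bmod m$ is separable and that its $r$ irreducible factors are given. There is an algorithm of cost $\tilde O(N^2+r^\omega)$ that outputs the irreducible factors of $F$ with probability at least $7/8$, and otherwise reports failure.*

The same method improves the cubic bound in characteristic zero.

**Theorem 3.** *Over a field of characteristic zero, a bivariate polynomial of total degree $d$ can be factored by a Las Vegas algorithm that uses an expected $O(d^\omega)$ field operations and factors univariate polynomials whose degrees sum to at most $d$.*

### 1.3 Proof techniques

**Multiplicities as unknowns.** After a random substitution, [DSS17] write a polynomial as $\prod_j(y-g_j)^{\gamma_j}$ with power series $g_j$. Its logarithmic derivative is $\sum_j\gamma_j/(y-g_j)$. They take the $\gamma_j$ as known, and sample this identity to get a small square system for the roots.

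We take the roots as known and solve for the weights that come from polynomial factors. These are the unknowns of classical trace recombination. Writing down the classical system already costs $rd^2$, so the task is to sample it without writing it down.

**Three random traces.** We pair the logarithmic derivative with a random polynomial $T(x,y)$. One remainder tree then gives $\Theta(d)$ equations in all the unknowns.

We prove that a weight vector which survives with noticeable probability agrees, to high order, with a rational function on the curve whose derivative is zero. The use of this derivative follows [Gao03, Lec06]. In characteristic $p$ the function may be a nonconstant $p$-th power. Two more traces exclude this. They compress the Frobenius condition of Niederreiter [Nie93], which was used for recombination in [Lec10].

**Few local factors.** A nonlinear substitution makes the Galois group of the curve contain a product of alternating groups. This is a form of the uniform position principle [Har80]; see [BJ12, Ent21] for its use in factorization statistics.

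Applying Chebotarev's theorem to the splitting field would need a modulus of degree about $d$, which is too expensive. We only have to control local factors of degree at most $d^{1/5}$. For these, a modulus of degree $\tilde O(d^{1/5})$ suffices.

### 1.4 Proof overview

**Proof idea of Theorem 2.** True factors satisfy all the trace equations. Any other weight vector satisfies them with probability at most $|K|^{-2N}$, so a union bound applies. Hashing then leaves $r+4$ equations in $r$ unknowns.

**Proof idea of Theorem 1.** We find the factors of degree at most $d^{1/5}$ directly. At most $d^{4/5}$ factors remain. After the substitution, each contributes only polylogarithmically many small local factors on average, and there are $O(d^{4/5})$ large local factors in total. Thus $r^\omega=\tilde O(d^{1.92})$.

**Proof idea of Theorem 3.** One trace suffices, and a dimension count replaces the union bound.

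## 2 Preliminaries

**Proposition 1.** *Let $F\in K[\bar x,y]$ be regular of degree $n$.*

1. *Every factor of $F$ is regular, up to a scalar.*
2. *Reduction modulo $F$, with respect to $y$, does not increase total degree.*
3. *If an element of $K[\bar x]$ is a polynomial of total degree at most $b$ in $\bar x$ and the roots of $F$, then it has degree at most $b$. In particular, the discriminant of $F$ has degree at most $n^2$.*

*Proof.* Both degrees are additive, which gives (1). No step of the division raises the total degree, which gives (2). For (3), extend the degree valuation of $K(\bar x)$ to an algebraic closure. The coefficient of $y^{n-i}$ has degree at most $i$, so every root has degree at most $1$. ∎

If $F(\bar\alpha,y)$ is separable, Newton iteration splits $F$ into linear factors $y-g_j$, where the $g_j\in\overline K[[\bar x-\bar\alpha]]$ have distinct constant terms (see [DSS17]).

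We use standard softly linear algorithms [GG13] for multiplication, division, univariate gcd and squarefree decomposition, product and remainder trees, multipoint evaluation, interpolation and Taylor shift. In particular, lifting a coprime factorization of a monic polynomial of degree $n$ from $m$ to $m^\sigma$ costs $\tilde O(n\sigma\deg m)$. The kernel of an $a\times b$ matrix costs $O((a+b)b^{\omega-1})$ field operations. We also use the following published results.

- **Univariate factoring** [KU11]. A polynomial of degree $n$ over $\mathbb F_Q$ can be factored in expected $n^{1.5+o(1)}(\log Q)^{1+o(1)}+n^{1+o(1)}(\log Q)^{2+o(1)}$ bit operations.
- **Weil bound** [AP96]. An absolutely irreducible plane curve over $\mathbb F_Q$ of degree at most $D$, possibly singular, has at most $Q+1+D^2\sqrt Q$ rational points.
- **Multiple transitivity** [Cam99]. A finite 6-transitive permutation group contains the alternating group. This relies on the classification of finite simple groups.

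## 3 Local factorization after a random substitution

Put
$$N=7d,\qquad \ell=\lceil d^{1/5}\rceil,\qquad h=\lceil\log_2N\rceil+1 .$$
Assume $d\ge d_0$, where the absolute constant $d_0$ ensures $2h\ell\le N$. Let $K$ be finite with $|K|\ge N^{30}$. For $u,w\in K[y]$ of degree at most $6$, define the ring homomorphism
$$\tau f:=f\bigl(y,\;y^7+u(y)+x\,w(y)\bigr).$$
It sends regular polynomials of degree $\delta$ to regular polynomials of degree $7\delta$.

**Theorem 4 (Few local factors).** *Let $f\in K[x,y]$ be regular and separable, of degree at most $d$, with no irreducible factor of degree at most $\ell$. Choose uniformly $u$ and $w$, a prime $k\in[h\ell,2h\ell]$, and a monic irreducible $m\in K[x]$ of degree $k$. Put $F=\tau f$. With probability at least $3/4$:*

1. *$\tau$ maps the irreducible factors of $f$ to those of $F$;*
2. *$F\bmod m$ is separable and has at most $Cd^{4/5}\log^2d$ irreducible factors, where $C$ is an absolute constant.*

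*Proof.* Write $f=\prod_cf_c$ with the $f_c$ regular and irreducible over $\overline K$. Put $F_c=\tau f_c$. Let $\Omega_c$ be the set of roots of $F_c$, and let $\Gamma$ be the Galois group of $F$ over $\overline K(x)$.

**Claim 5 (Large Galois group).** *With probability at least $0.99$ over $u,w$, the polynomial $F$ is separable and $\Gamma\supseteq\prod_c\mathrm{Alt}(\Omega_c)$.*

*Proof of Claim 5.* Let $\bar u=(u_0,\dots,u_6)$ be indeterminates. Put $U(y)=y^7+\sum_iu_iy^i$ and $\Phi=f(y,U(y))$, and define $\Phi_c$ likewise. These are regular polynomials in $(\bar u,y)$.

*$\Phi$ is separable.* Suppose a specialization of $\Phi$ has a multiple root $y_0$. Then $P=(y_0,U(y_0))$ lies on the curve $f=0$, and $f_x(P)+f_y(P)U'(y_0)=0$.

- If $f_y(P)\ne0$, then $P$ prescribes both $U(y_0)$ and $U'(y_0)$. These are two independent affine conditions on $\bar u$, while $P$ varies on a curve.
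- Only finitely many points of the curve have $f_y(P)=0$, and each imposes one condition.

So the specializations with a multiple root form a set of dimension at most $6$. Hence the discriminant of $\Phi$ is nonzero.

*Transitivity over $\overline K(\bar u)$.* Fix $j\le6$ and indices $c_1,\dots,c_j$, repetitions allowed. Let $X$ be the variety of tuples $(\bar u,P_1,\dots,P_j)$ such that $P_i$ lies on $f_{c_i}=0$ and on the graph of $U$, and the $P_i$ have distinct first coordinates.

Interpolation determines $u_0,\dots,u_{j-1}$ from the remaining data. So $X$ is the product of $\mathbb A^{7-j}$ with a nonempty open subset of a product of $j$ irreducible curves. Thus $X$ is irreducible of dimension $7$.

A tuple of distinct roots $y_i$ of $\Phi_{c_i}$ gives a point of $X$ of transcendence degree $7$ over $\overline K$, that is, a generic point. Therefore all such tuples are conjugate over $\overline K(\bar u)$.

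*Specialization.* We need this for 6-tuples of roots of one $\Phi_c$, and for pairs of roots of two different $\Phi_c$. There are at most $N^2$ such types. For each type, choose $\lambda_i\in\overline K$ so that distinct tuples have distinct values $\sum_i\lambda_iy_i$, and put
$$R(\bar u,z)=\prod_{\text{tuples}}\Bigl(z-\sum_i\lambda_iy_i\Bigr)\in\overline K[\bar u,z].$$
This polynomial is irreducible and separable. By Proposition 1, it is regular in $z$ of degree at most $N^6$.

Identify $u,w$ with their coefficient vectors. Then $F=\Phi(u+xw,y)$, and $R(u+xw,z)$ is the corresponding product over tuples of roots of $F$. By Lemma 11, it is irreducible over $\overline K$ and separable, except with probability $2N^{24}/|K|$. Also, $F$ is separable except with probability $N^2/|K|$. The total failure probability is below $0.01$.

Outside these events, $\Gamma$ is 6-transitive on each $\Omega_c$ and transitive on each $\Omega_c\times\Omega_{c'}$ with $c\ne c'$. Since $|\Omega_c|\ge7$, Lemma 12 proves the claim. □

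Fix $u,w$ as in Claim 5. Each $F_c$ is then absolutely irreducible, and $\tau$ commutes with the Frobenius of $K$. This proves (1).

Fix $k$. Let $E/K$ be the extension of degree $k$, put $Q=|E|$, and choose $\alpha\in E$ uniformly. All counts below are defined to be zero when $F(\alpha,y)$ is not separable.

**Claim 6 (Small divisors).** *Let $P$ be an irreducible factor of $F$ over $E$, and let $1\le i\le k$. The expected number of monic divisors of $P(\alpha,y)$ in $E[y]$ of degree $i$ is at most $2$.*

*Proof of Claim 6.* The polynomial $P$ is a product of $\kappa$ of the $F_c$, which the Frobenius of $E$ permutes cyclically. The root set of a divisor in $E[y]$ is invariant under Frobenius. So it contains exactly $i/\kappa$ roots of each of these $F_c(\alpha,y)$.

Let $\mathcal S$ be the family of sets of roots of $P$ that contain exactly $i/\kappa$ elements from each of these $\Omega_c$. If $\mathcal S$ is empty, there is nothing to prove. Otherwise $\Gamma$ is transitive on $\mathcal S$, by Claim 5. Put $D=i|\mathcal S|\le N^{2k}$, so that $Q\ge16D^4$.

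Choose $\lambda\in E$ such that the elements $\prod_{g\in S}(\lambda-g)$, for $S\in\mathcal S$, are distinct. This excludes at most $i|\mathcal S|^2<Q$ values. Put
$$R(x,z)=\prod_{S\in\mathcal S}\Bigl(z-\prod_{g\in S}(\lambda-g)\Bigr).$$
Its coefficients are symmetric in each $\Omega_c$ and fixed by Frobenius, so $R\in E[x,z]$. It is absolutely irreducible by transitivity. By Proposition 1, it has total degree at most $D$, and its nonzero discriminant has degree at most $D^2$.

If the discriminant does not vanish at $\alpha$, distinct divisors give distinct roots of $R(\alpha,z)$ in $E$. For the other values of $\alpha$ there are at most $D$ divisors. By the Weil bound, the expectation is at most
$$\frac{Q+1+D^2\sqrt Q+D^3}{Q}\le2 .\qquad\square$$

Let $X_P$ count the irreducible factors of $P(\alpha,y)$ of degree at most $\ell$. Form $\lfloor X_P/h\rfloor$ disjoint groups of $h$ such factors. Each group yields $2^h-1$ nonconstant divisors of degree at most $h\ell\le k$. Since $2^h>k$, Claim 6 gives
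$$\mathbb E[X_P]\le h+\frac{2kh}{2^h-1}\le3h .$$
At most $N/\ell$ factors of $F(\alpha,y)$ have degree above $\ell$. So the number $r$ of its irreducible factors satisfies $\mathbb E[r]\le N/\ell+3hs_k$, where $s_k$ is the number of irreducible factors of $F$ over $E$.

Now average over $k$. Over $K$, the polynomial $F$ has at most $d/\ell\le d^{4/5}$ irreducible factors. A factor with $\kappa\le d$ absolutely irreducible components splits over $E$ into $\gcd(\kappa,k)$ factors. At most five of the available primes divide $\kappa$. By Chebyshev's bound there are $\Omega(h\ell/\log d)$ available primes. Hence $\mathbb E[\gcd(\kappa,k)]=O(\log d)$, and
$$\mathbb E[r]=O(d^{4/5}\log^2d).$$

Since $k$ is prime, choosing $m$ amounts to choosing $\alpha$ conditioned on $\alpha\notin K$. This at most doubles expectations and probabilities. In particular, $F\bmod m$ is inseparable with probability at most $2N^2/Q<0.01$. Markov's inequality now gives (2). ∎

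## 4 Main Results

### 4.1 Recombination from three traces: Proof of Theorem 2

Put $\sigma=\lceil40N/k\rceil$ and $M=m^\sigma$. Lift the given factorization to $F\equiv\varphi_1\cdots\varphi_r\pmod M$, with each $\varphi_i$ monic in $y$.

Fix a root $\alpha$ of $m$, and let $g_1,\dots,g_n\in\overline K[[x-\alpha]]$ be the roots of $F$. Modulo $(x-\alpha)^\sigma$, each $\varphi_i$ is a product of some of the $y-g_j$. For $v\in K^r$, write $v(g_j)=v_i$ when $g_j$ belongs to $\varphi_i$. Call $v$ *global* if it is constant on the roots of each irreducible factor of $F$. We will compute the space of global vectors in $\mathbb F_p^r$.

For $T\in K[x,y]$, let $t_i(T)$ be the coefficient of $y^{-1}$ in $T\,\partial_y\varphi_i/\varphi_i$, expanded in powers of $1/y$ over $K[x]/M$. We represent it by a polynomial of degree less than $\deg M$. Put $t_v=\sum_iv_it_i$. The logarithmic derivative identity gives
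$$t_v(T)\equiv\sum_{j=1}^nv(g_j)\,T(x,g_j)\pmod{(x-\alpha)^\sigma}.\tag{1}$$

Let $\operatorname{ord}$ denote $k$ times the order of vanishing at $\alpha$. The degree of a rational function is the degree of its numerator minus that of its denominator. A polynomial over $K$ that vanishes to order $e$ at $\alpha$ is divisible by $m^e$. Hence, for nonzero $B\in K[x]$,
$$0\ne\psi\in B^{-1}K[x]\quad\Longrightarrow\quad\operatorname{ord}\psi\le\deg B+\deg\psi.\tag{2}$$

**The equations.** Fix $\mathcal B\subseteq K$ of size $12N$. We use three polynomials, each of degree less than $n$ in $y$.

- $T_1$ is uniform in the space $\mathcal P$ of such polynomials with $\deg_x<2N$.
- $T_2$ is uniform with $\deg_x<12N$, and independent of $T_1$.
- $T_3$ has $\deg_x<12N$ and satisfies $T_3(\beta,y)\equiv T_2(\beta,y)^p\pmod{F(\beta,y)}$ for all $\beta\in\mathcal B$.

We impose the following conditions on $v\in\mathbb F_p^r$. All of them are $\mathbb F_p$-linear.

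- **(I)** $\deg t_v(T_1)<3N$.
- **(II)** $\deg t_v(T_2)<13N$ and $\deg t_v(T_3)<13N$.
- **(III)** $t_v(T_3)(\beta)=t_v(T_2)(\beta)^p$ for all $\beta\in\mathcal B$.

**Claim 7 (Completeness).** *Every global $v\in\mathbb F_p^r$ satisfies (I)–(III).*

*Proof of Claim 7.* By linearity, assume that $v$ is the indicator of an irreducible factor $F_a$. The sum in (1) is then a polynomial in $K[x]$ of degree at most $\deg T$, by Proposition 1. For our three polynomials this is less than $\deg M$, so the sum equals $t_v(T)$. This gives (I) and (II).

The value of the sum at $\beta$ is the sum of $T(\beta,\cdot)$ over the roots of $F_a(\beta,y)$, with multiplicity. Since taking $p$-th powers is additive, (III) follows. □

Let $\mathcal A=K(x)[y]/F$. For $\rho\in\mathcal A$, write $\rho(g_j)$ for its value at $y=g_j$, so that $\operatorname{Tr}\rho=\sum_j\rho(g_j)$. As $F$ is separable, $\partial=d/dx$ extends to $\mathcal A$ by $\partial y=-F_x/F_y$. Put
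$$\mathcal N_v=\{T\in\mathcal P:\deg t_v(T)<3N\}.$$
The next claim holds over any perfect field and does not use the irreducibility of the $\varphi_i$.

**Claim 8 (Surviving vectors come from functions).** *Let $v\in K^r$, and suppose that $\mathcal N_v$ has codimension less than $2N$ in $\mathcal P$. Then there are $\rho\in\mathcal A$ and a nonzero $B\in K[x]$ of degree less than $2N$ such that, with $\psi(T):=\operatorname{Tr}(\rho T)$:*

- *(a) for $b<n$, the function $\psi_b:=\psi(y^b)$ lies in $B^{-1}K[x]$ and has degree less than $3N$;*
- *(b) $\operatorname{ord}(\psi(T)-t_v(T))>38N$ whenever $\deg_yT<n$, and $\operatorname{ord}(\rho(g_j)-v(g_j))>38N$ for all $j$;*
- *(c) $\partial\rho=0$.*

*Proof of Claim 8.* For each $b<n$, the $2N$-dimensional space $\{B_by^b:\deg B_b<2N\}$ meets $\mathcal N_v$ nontrivially. So there are $B_b\ne0$ and $A_b$ with
$$B_b\,t_v(y^b)\equiv A_b\pmod M,\qquad\deg B_b<2N,\qquad\deg A_b<3N .$$
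Put $\psi_b=A_b/B_b$. Then $\operatorname{ord}(\psi_b-t_v(y^b))>40N-2N$. The trace form is nondegenerate, so there is a unique $\rho$ with $\operatorname{Tr}(\rho y^b)=\psi_b$ for all $b<n$. The first part of (b) follows by $K[x]$-linearity.

*A common denominator.* Let $L_b$ be the lcm of the reduced denominators of $\psi_0,\dots,\psi_b$, with $L_{-1}=1$. We show by induction that $\deg L_b<2N$. The induction hypothesis gives $\deg L_b<4N$.

Let $\mathcal P_b\subseteq\mathcal P$ consist of the polynomials of degree at most $b$ in $y$. For $T\in\mathcal P_b\cap\mathcal N_v$, the difference $\psi(T)-t_v(T)$ lies in $L_b^{-1}K[x]$, has degree less than $5N$, and has order greater than $38N$. By (2), it is zero. In particular, $\psi(T)$ is a polynomial.

Hence the map $\mathcal P_b\to K(x)/K[x]$ induced by $\psi$ has rank less than $2N$. Each $\psi_j$ has a denominator of degree less than $2N$. So the image of this map is the whole $K[x]$-module generated by $\psi_0,\dots,\psi_b$. That module is $L_b^{-1}K[x]/K[x]$, of dimension $\deg L_b$. This completes the induction, and $B=L_{n-1}$ satisfies (a).

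*Values at the roots.* Write
$$\frac{F(x,Y)-F(x,y)}{Y-y}=\sum_{b<n}E_b(x,y)\,Y^b ,$$
where $\deg E_b<n$. For any values $z_1,\dots,z_n$, we have
$$\sum_{b<n}\Bigl(\sum_{j'}z_{j'}g_{j'}^b\Bigr)E_b(x,g_j)=z_j\,F_y(x,g_j).$$
Apply this to $z_j=\rho(g_j)-v(g_j)$. The inner sums have order greater than $38N$, by (1). Since $F_y(x,g_j)$ is a unit, the second part of (b) follows.

Applying the same identity to $z_j=\rho(g_j)$ gives $\rho=G/H$, where
$$G=\sum_b(B\psi_b)E_b,\qquad H=BF_y,\qquad\deg G<6N,\qquad\deg H<3N .$$

*The derivative.* In $\mathcal A$ we have $H^2F_y\,\partial\rho=J$, where
$$J=(G_xH-GH_x)F_y-(G_yH-GH_y)F_x .$$
Let $J_0=J\bmod F$. By Proposition 1, $\deg J_0<10N$.

Differentiation kills the constants $v(g_j)$ and lowers $\operatorname{ord}$ by at most $k\le N$. Hence $\operatorname{ord}J_0(x,g_j)>37N$ for every $j$. The Vandermonde determinant of the $g_j$ is a unit, so every coefficient of $J_0$ in $y$ has order greater than $37N$. By (2), $J_0=0$. Since $H^2F_y$ is invertible in $\mathcal A$, (c) follows. □

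**Claim 9 (Soundness).** *A vector $v\in\mathbb F_p^r$ that is not global satisfies (I)–(III) with probability at most $|K|^{-2N}$.*

*Proof of Claim 9.* If $\mathcal N_v$ has codimension at least $2N$, condition (I) gives the bound. Otherwise take $\rho,B,\psi$ from Claim 8. They depend only on $v$. For $b<n$, put
$$\Theta_b=\psi(y^{pb})-\psi_b^{\,p}=\sum_j\bigl(\rho(g_j)-\rho(g_j)^p\bigr)g_j^{\,pb}.$$

*Some $\Theta_b$ is nonzero.* The $g_j^p$ are distinct. So if all the $\Theta_b$ vanish, then every $\rho(g_j)$ lies in $\mathbb F_p$, and it equals $v(g_j)$ by Claim 8(b). Roots of one irreducible factor are conjugate over $K(x)$, so $\rho$ takes the same value at all of them. Then $v$ is global, a contradiction. Fix $b$ with $\Theta_b\ne0$.

*$\Theta_b$ has few zeros.* The remainder of $y^{pb}$ modulo $F$ has total degree at most $pb$. So $\psi(y^{pb})$ lies in $B^{-1}K[x]$ and has degree less than $pb+3N\le3pN$. Thus $B^p\Theta_b$ is a polynomial of degree less than $5pN$.

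Moreover, $\partial\Theta_b=\operatorname{Tr}(y^{pb}\,\partial\rho)=0$. Hence $B^p\Theta_b$ is a $p$-th power, and it has fewer than $5N$ distinct roots. It follows that the set
$$\mathcal B'=\{\beta\in\mathcal B:B(\beta)\ne0,\ \Theta_b(\beta)\ne0\}$$
has at least $5N$ elements.

*The test fails.* Suppose that (II) and (III) hold. For $T\in\{T_2,T_3\}$, the difference $\psi(T)-t_v(T)$ lies in $B^{-1}K[x]$, has degree less than $15N$, and has order greater than $38N$. So it is zero.

For $\beta\in\mathcal B'$, the polynomial $T_3-(T_2^p\bmod F)$ is divisible by $x-\beta$. Therefore $\psi(T_3)(\beta)=\psi(T_2^p)(\beta)$. Writing $T_2=\sum_aS_a(x)y^a$, condition (III) becomes
$$\sum_{a<n}S_a(\beta)^p\,\Theta_a(\beta)=0\qquad(\beta\in\mathcal B').$$
Condition on all the $S_a$ with $a\ne b$. The values $S_b(\beta)^p$ are still independent and uniform in $K$. So these equations hold with probability at most $|K|^{-5N}$. □

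By a union bound, the solutions of (I)–(III) are exactly the global vectors, except with probability $p^r|K|^{-2N}\le1/16$.

**Solving the system.** Expand the equations over $\mathbb F_p$. This gives a matrix with $r$ columns and $\tilde O(N)$ rows. Multiply it on the left by a uniformly random Toeplitz matrix with $r+4$ rows. Such a matrix maps each fixed nonzero vector to a uniform vector. So the kernel grows with probability at most $p^rp^{-r-4}\le1/16$.

Compute the kernel $W$. Put $i$ and $i'$ in the same class if all vectors of $W$ agree at these two coordinates. For each class, multiply its $\varphi_i$ modulo $M$. Output the products if they are all regular, and otherwise report failure.

If $W$ is the space of global vectors, the output is the factorization of $F$. This happens with probability at least $7/8$.

Every output is correct. Indeed, $W$ always contains the global vectors, so each class lies within one irreducible factor. If the class products are regular, their product has degree $n<\deg M$ and is congruent to $F$, so it equals $F$. Each class product is therefore an irreducible factor.

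**Cost analysis.** Lifting costs $\tilde O(N^2)$. Computing $T_3$ takes $12N$ univariate modular powerings, together with multipoint evaluation and interpolation, for a total of $\tilde O(N^2)$.

The trace $t_i(T)$ is the coefficient of $y^{\deg_y\varphi_i-1}$ in $T\,\partial_y\varphi_i\bmod\varphi_i$. So one remainder tree gives all $r$ traces of $T$ in $\tilde O(N)$ operations in $K[x]/M$, which cost $\tilde O(N^2)$.

Forming and hashing one column costs $\tilde O(N)$, and the kernel costs $\tilde O(r^\omega)$. The classes are found by sorting, and their products by product trees. The total is $\tilde O(N^2+r^\omega)$. ∎

### 4.2 The factoring algorithm: Proof of Theorem 1

We first remove the small factors. The linear system used for this is classical [Kal85, Len85], and it also appears in [DSS17].

**Claim 10 (Small factors).** *Take the parameters of Section 3. Let $f$ be regular of degree at most $d$, with $f(0,y)$ separable. All irreducible factors of $f$ of degree at most $\ell$ can be found and divided out in expected time $\tilde O(d^2)$.*

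*Proof of Claim 10.* Factor $f(0,y)$ and lift the factors modulo $x^{\ell^2+1}$. For each lifted factor $\varphi$ of degree at most $\ell$ in $y$, look for a nonzero $G$ of least total degree, at most $\ell$, such that
$$G\equiv0\pmod{\varphi,\ x^{\ell^2+1}}.$$
This system has $O(\ell^2)$ unknowns and $O(\ell^2\deg_y\varphi)$ equations. Using binary search on the degree, all these systems together cost $\tilde O(d\ell^{2\omega})=\tilde O(d^{1.96})$.

Suppose $\varphi$ belongs to an irreducible factor $f_a$ of degree at most $\ell$. Then $f_a$ is a solution. For any solution $G$, the resultant $\operatorname{Res}_y(G,f_a)$ has degree at most $\ell^2$ and is divisible by $x^{\ell^2+1}$, so it vanishes. Thus the least solution is $f_a$, up to a scalar. Conversely, a least solution that divides $f$ is irreducible, because its irreducible factor containing $\varphi$ is also a solution.

Discard duplicates and candidates that are not regular up to a scalar. Choose $\beta\in K$ at random, and keep $G$ if $G(\beta,y)$ divides $f(\beta,y)$. This costs $\tilde O(d)$ per candidate. A non-divisor leaves a nonzero remainder of degree at most $d$, so it is kept with probability at most $d/|K|$. Finally, divide $f$ by the product of the kept candidates. If the division is not exact, repeat with a new $\beta$. □

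**Randomized Algorithm.** The input is $f\in\mathbb F_q[x,y]$ of total degree $d$.

1. Construct an extension $K/\mathbb F_q$ of degree $O(\log 2d)$ with $|K|\ge(7\max(d,d_0))^{30}$. Use Lemma 13 to change coordinates and compute the squarefree decomposition. Run Steps 2–5 on each part. In those steps, $f$ denotes the part and $d$ is the maximum of its degree and $d_0$.
2. Remove the factors of degree at most $\ell$, using Claim 10. If nothing remains, this part is done.
3. Choose $u,w,k,m$ as in Theorem 4, and compute $F=\tau f$. Repeat this step if $w=0$, if $F\bmod m$ is inseparable, or if $F\bmod m$ has more than $Cd^{4/5}\log^2d$ irreducible factors.
4. Factor $F$ using Theorem 2. On failure, return to Step 3.
5. Write each factor as $F_a=\sum_jc_j(y)x^j$. If some $c_j$ is not divisible by $w^j$, return to Step 3. Otherwise record
$$f_a=\sum_j\frac{c_j(x)}{w(x)^j}\bigl(y-x^7-u(x)\bigr)^j .$$
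6. Undo the change of coordinates. Scale each factor to have leading coefficient $1$ in a fixed monomial order. Output the product over each orbit of the $q$-power Frobenius, with the multiplicity found in Step 1.

**Correctness.** In Step 5 we have $\tau f_a=F_a$. Since $w\ne0$, the map $\tau$ is injective, so $f=\prod_af_a$. A proper factorization of $f_a$ would give one of $F_a$, by Proposition 1. Hence the $f_a$ are irreducible over $K$, and Step 6 gives the irreducible factors over $\mathbb F_q$.

By Theorems 4 and 2, each pass through Steps 3–5 succeeds with probability at least $\frac34\cdot\frac78$.

**Cost analysis.** Computing $\tau f$ takes one Taylor shift over $K[y]$, followed by multiplying the coefficients by powers of $w$. All polynomials involved have degree $O(d)$ in each variable, so the cost is $\tilde O(d^2)$. Step 5 reverses this at cost $\tilde O((\deg F_a)^2)$ per factor.

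We have $k=\tilde O(d^{1/5})$. Rejection sampling finds $m$ in expected time $\tilde O(k^3)$. To apply [KU11], present $K[x]/m$ as a simple extension of $\mathbb F_p$ generated by a random element. Linear algebra does this, and converts all coefficients, in expected time $\tilde O(k^3+dk^2)$. Factoring $F\bmod m$ then costs $d^{1.7+o(1)}(\log dq)^{O(1)}$.

Step 4 costs $\tilde O(d^2+d^{4\omega/5})=\tilde O(d^2)$. Step 6 costs $\tilde O(d^2)$, with the orbits identified by sorting. Finally, the squares of the degrees of the squarefree parts sum to at most the square of the input degree. This proves Theorem 1. ∎

## 5 Extension to characteristic zero: Proof of Theorem 3

By Lemma 13, it suffices to factor a regular $F$ of degree $d$ with $F(0,y)$ separable. Factor $F(0,y)$ over $K$. Use the construction of Section 4.1 with $m=x$ and $N=\max(d,2)$, imposing only condition (I). Global vectors satisfy (I), as in Claim 7.

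Let $v\in\overline K^r$, and suppose that $\mathcal N_v$ has codimension less than $2N$ over $\overline K$. Apply Claim 8 over $\overline K$. In characteristic zero, $\partial\rho=0$ makes each $\rho(g_j)$ a constant, and this constant is $v(g_j)$. So $v$ is constant on the roots of each absolutely irreducible factor.

The group $\operatorname{Gal}(\overline K/K)$ preserves the set of roots belonging to each $\varphi_i$. It also permutes transitively the absolutely irreducible components of each irreducible factor over $K$. Hence $v$ is global.

Consequently, the pairs $(v,T)$ with $v$ not global and $T\in\mathcal N_v$ form a constructible set of dimension at most
$$r+\dim\mathcal P-2N<\dim\mathcal P .$$
So for some $T_1$ over $\overline K$, the solutions of (I) are exactly the global vectors.

The matrix of (I) has $O(N)$ rows and $r$ columns, and its entries are linear in $T_1$. It has the correct kernel whenever a certain nonzero minor, of degree at most $r$, does not vanish. By the Schwartz–Zippel lemma, choosing the coefficients of $T_1$ from $\{1,\dots,8N\}$ succeeds with probability at least $7/8$.

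Building the matrix costs $\tilde O(d^2)$, and its kernel costs $O(d^\omega)$. We recover and certify the factors as in Section 4.1. On failure we repeat with a new $T_1$, which needs no further univariate factoring. ∎

## 6 Conclusion

Over finite fields, randomized bivariate factoring has the same exponent in the total degree as multiplication. The result is asymptotic, and its logarithmic factors are large. Several questions remain open.

1. Can a polynomial of bidegree $(d_x,d_y)$ be factored in time $\tilde O(d_xd_y)$? Our substitution achieves this only when the two degrees are comparable.
2. Can Theorem 3 be improved to $\tilde O(d^2)$? Over an algebraically closed field all local factors are linear, so Theorem 4 has no analogue.
3. Is there a deterministic softly linear reduction to univariate factoring?

## A Useful in Section 3

The first lemma is a version of Kaltofen's effective irreducibility theorem [Kal95]. We prove the form that we need.

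**Lemma 11 (Restriction to a line).** *Let $K$ be finite, and let $R\in\overline K[\bar u,z]$ be irreducible, separable, and regular in $z$ of degree $D$. For uniform vectors $u,w$ over $K$, the polynomial $R(u+xw,z)$ is separable and irreducible over $\overline K$, except with probability at most $2D^4/|K|$.*

*Proof.* Except with probability $D^2/|K|$, the polynomial $R(u,z)$ is separable. Fix such a $u$, and let $\bar w$ be indeterminates.

The polynomial $R^*=R(u+x\bar w,z)$ is irreducible over $\overline K(\bar w)$. Otherwise Gauss's lemma would give monic polynomial factors, and setting $x=1$ would factor $R$. By Newton iteration, $R^*$ has a root $g=\sum_jg_j(\bar w)x^j$, with $g_j$ homogeneous of degree $j$.

Consider the linear system $G(x,g)\equiv0\pmod{x^{D^2}}$, where $G(x,z)$ has total degree less than $D$. Suppose it had a nonzero solution over $\overline K(\bar w)$. Then $\operatorname{Res}_z(G,R^*)$ would be nonzero, of degree less than $D^2$, and divisible by $x^{D^2}$. This is impossible.

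The matrix of the system has at most $D^2$ columns, and its entries have degree less than $D^2$ in $\bar w$. So it has a nonzero maximal minor of degree at most $D^4$. This minor vanishes at $w$ with probability at most $D^4/|K|$. If it does not vanish, no nonzero polynomial of degree less than $D$ has the specialized $g$ as a root. Then $R(u+xw,z)$ is irreducible. ∎

**Lemma 12 (Product of alternating groups).** *Let $\Gamma\le\prod_c\mathrm{Sym}(\Omega_c)$, where there are finitely many finite sets $\Omega_c$, each of size at least $7$. Suppose $\Gamma$ is 6-transitive on each $\Omega_c$ and transitive on each $\Omega_c\times\Omega_{c'}$ with $c\ne c'$. Then $\Gamma\supseteq\prod_c\mathrm{Alt}(\Omega_c)$.*

*Proof.* Let $\Delta$ be the last term of the derived series of $\Gamma$. By 6-transitivity, $\Delta$ projects onto each $\mathrm{Alt}(\Omega_c)$.

By Goursat's lemma, the projection of $\Delta$ to two coordinates is either the full product or the graph of an isomorphism. In degree at least $7$, such an isomorphism is induced by a bijection $\pi:\Omega_c\to\Omega_{c'}$. In that case $\Delta$ has two orbits on $\Omega_c\times\Omega_{c'}$, namely the graph of $\pi$ and its larger complement. Since $\Delta$ is normal, $\Gamma$ preserves both orbits. This contradicts transitivity.

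So $\Delta$ surjects onto every pair of factors. A subgroup of a finite product of finite perfect groups with this property is the whole product [Rib76]. ∎

## B Useful in Section 4

The following reduction is standard; compare [Lec08].

**Lemma 13 (Normalization).** *Let $f\in K[x,y]$ have total degree $d\ge1$, where $K$ has characteristic zero or is finite with $|K|\ge12d^3$. In expected time $\tilde O(d^2)$ one can find an invertible affine change of variables and a decomposition $f=c\prod_jf_j^{\,j}$ in the new variables. Here $c\in K$, the $f_j$ are regular, and the $f_j(0,y)$ are separable and pairwise coprime.*

*Proof.* Make all random choices from a subset of $K$ of size $12d^3$. Substitute $x\mapsto x+\gamma y$ for a random $\gamma$. This takes one Taylor shift per homogeneous part.

For all but $d$ values of $\gamma$, the result is regular up to a scalar. An absolutely irreducible factor has a nonzero partial derivative, so its new $y$-derivative vanishes for at most one $\gamma$. Thus, outside $2d$ values of $\gamma$, the squarefree part of $f$ is regular and separable. Its discriminant has degree at most $d^2$.

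Choose $\beta_0,\dots,\beta_d$ at random. With overall probability at least $1/2$, the value $\gamma$ is good, and the $\beta_i$ are distinct and avoid the zeros of this discriminant. In that case the squarefree decomposition of each $f(\beta_i,y)$ is the specialization of that of $f$.

Compute these $d+1$ univariate decompositions, and interpolate the at most $d$ non-leading coefficients of the $f_j$. Check that the $f_j$ are regular and that the product identity holds, and repeat if a check fails. Finally, substitute $x\mapsto x+\beta_0$. Each stage costs $\tilde O(d^2)$. ∎
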